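\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Lagrange's theorem for $q$-deformed reals]{Lagrange's theorem for $q$-deformed reals,
Farey triangulations and\\ continued fractions of algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A weighted version of the Farey triangulation attaches to every real number $x$ a series $[x]_q$
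with integer coefficients.
We prove that this series is algebraic, or satisfies a linear differential equation with polynomial coefficients,
if and only if $x$ is rational or quadratic.
We deduce this from a general periodicity theorem, which also answers Khinchin's question
for function fields of characteristic zero:
the continued fraction of an algebraic Laurent series of degree at least three
has infinitely many distinct partial quotients.
\end{abstract}

\maketitle

\section{Introduction}

Conway and Coxeter \cite{CoCo} showed that friezes of positive integers come from triangulated polygons.
Morier-Genoud, Ovsienko and Tabachnikov \cite{MOT} placed these polygons in the Farey graph.
Using the fact that the rows of a frieze solve a three-term recurrence with periodic coefficients,
they classified the $\SL_2(\Z)$-tilings of the torus with a positive rectangular domain.
Short \cite{Sho} then replaced polygons by arbitrary Farey paths.
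An irrational number $x$ determines an infinite triangulated Farey polygon, and
Lagrange's theorem says that its triangulation is eventually periodic exactly when $x$ is quadratic.

Morier-Genoud and Ovsienko \cite{MO1,MO2} introduced a parameter $q$ into this picture.
They obtained a $q$-deformation of friezes and, for every real $x$, a Laurent series $[x]_q$ with integer coefficients,
called a \emph{$q$-deformed real number}.
For instance, the golden ratio gives the series
$$
X=1+q^2-q^3+2q^4-4q^5+8q^6-\cdots,
\qquad
qX^2-(q^2+q-1)X-1=0.
$$

Every quadratic irrational gives a quadratic function of $q$, see \cite{LM}, and the metallic numbers
are studied in detail in \cite{Ped}.
For arbitrary $x$, the optimal lower bound for the radius of convergence was recently proved by Etingof and Ovsienko \cite{EO};
see also \cite{Elz} for the relation to Kleinian groups.
The algebraic nature of $[x]_q$ beyond the quadratic case has been much less clear.
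Ovsienko and Ustinov \cite{OU} deformed the cubic equations of the regular heptagon and nonagon,
but the coefficients of their equations are themselves infinite series.
Does a cubic irrational give an algebraic function?
Do the coefficients of $[e]_q$ or $[\pi]_q$ satisfy a linear recurrence with polynomial coefficients?

We answer such questions for all real numbers at once.

The series $[x]_q$ is algebraic if and only if $x$ is rational or quadratic (Theorem~\ref{QThm}).
In every other case it satisfies no linear differential equation with polynomial coefficients,
and its analytic continuation cannot have only finitely many singular points.

This follows from a result in which $q$ plays no role (Theorem~\ref{MainThm}).
Khinchin \cite{Khi} asked whether a real algebraic number of degree at least three can have
only finitely many distinct partial quotients.
The question is open; see \cite{Bug} for the case of expansions of low complexity.
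For Laurent series in characteristic two, Baum and Sweet \cite{BS} showed that this can happen.
We prove that \emph{it never happens for Laurent series in characteristic zero}.

The closest earlier results we know are the following.
Szeg\H{o} \cite{Sze} proved the analogous periodicity theorem for power series with finitely many distinct coefficients.
For continued fractions of self-adjoint Jacobi matrices, our theorem follows from the work of
Remling \cite{Rem}, which extends that of Kotani \cite{Kot}; see also \cite{BrSi}.
Their method relies on self-adjointness, which fails for the fractions attached to $[x]_q$.
For algebraic functions in general position, Aptekarev and Yattselev \cite{AY} found strong asymptotics of the convergents.
Zannier \cite{Zan} studied the degrees and heights of the partial quotients of square roots.
We assume neither self-adjointness nor general position.

The proof combines Stahl's extremal domain \cite{St1} with an arithmetic argument of P\'olya's type \cite{Pol}.
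It shows that the $n$-th tail of the continued fraction satisfies a quadratic equation up to an error of high order.
The degree of this equation is allowed to grow linearly with $n$, so that crude asymptotics suffice.
Comparing consecutive equations then forces them to be exact.

\section{Farey triangulations and $q$-deformed reals}

In this section, we turn the triangulation attached to $x$ into a continued fraction
with only three possible partial quotients.

\subsection{The word of an irrational number}
Let $x>0$ be irrational.
Start with the Farey edge $(\frac01,\frac10)$.
Given an edge $(\frac ab,\frac cd)$ with $\frac ab<x<\frac cd$, attach the triangle with third vertex $\frac{a+c}{b+d}$,
and pass to the new edge that encloses $x$.
At the $i$-th step, put $\e_i=1$ if $x$ is larger than the new vertex, and $\e_i=0$ otherwise.

The word $\e_1\e_2\e_3\ldots$ encodes the resulting infinite triangulated polygon.
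If $x=[c_0;c_1,c_2,\ldots]$ is the usual continued fraction, then this word is $1^{c_0}0^{c_1}1^{c_2}\ldots$
By Lagrange's theorem, it is eventually periodic if and only if $x$ is quadratic.

\subsection{The deformation}
Consider the two maps
$$
M_1(X)=qX+1,\qquad M_0(X)=\frac{qX}{qX+1}.
$$
Both are $q$-adic contractions of $\Z[[q]]$.

\begin{defn}[\cite{MO1,MO2}]
The $q$-deformation of an irrational $x>0$ is
$$
[x]_q=\lim_{n\to\infty}M_{\e_1}\circ\cdots\circ M_{\e_n}(1)\in\Z[[q]].
$$
For negative irrational $x$, it is determined by the rule $[x+1]_q=q[x]_q+1$.
\end{defn}

The terms of this sequence are the $q$-deformations of the vertices of the polygon.
For rational $x$, the series $[x]_q$ is a rational function.

\subsection{A continued fraction with three partial quotients}
Put
\begin{equation}
\label{Change}
q=-t^2,\qquad z=\frac1t-t,\qquad \mu(X)=\frac{(1+t)X-t}{1+tX}.
\end{equation}
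Note that $\Z[[t]]=\Z[[1/z]]$, and that $\mu$ has determinant $1+t+t^2$.

\begin{thm}
\label{CFThm}
For every irrational $x>0$, one has
$$
\e_1-\mu\bigl([x]_q\bigr)=
\cfrac{1}{z+\e_1-\e_2+\cfrac{1}{z+\e_2-\e_3+\cfrac{1}{z+\e_3-\e_4+\cdots}}}\,.
$$
\end{thm}

\begin{proof}
A direct calculation gives
$$
z+1-\mu(X)=\frac{1+t(1+qX)}{t(1+tX)},\qquad
z-\mu(X)=\frac{1+(1+t)qX}{t(1+tX)}.
$$
For both $\e=1$ and $\e=0$, it follows that
$$
\mu(M_\e(X))=\e-\frac{1}{z+\e-\mu(X)}.
$$
Let $X_i$ be the series defined by the word $\e_i\e_{i+1}\ldots$, so that $X_i=M_{\e_i}(X_{i+1})$.
The series $\theta_i=\e_i-\mu(X_i)$ satisfy
$\theta_i=1/(z+\e_i-\e_{i+1}+\theta_{i+1})$ and belong to $z^{-1}\Z[[1/z]]$.
Iterating this relation proves the formula.
\end{proof}

\begin{ex}
The golden ratio has the word $101010\ldots$, and the partial quotients are $z+1,\,z-1,\,z+1,\,z-1,\ldots$
The number $\sqrt2$ has the word $1001100\ldots$, and they repeat the block $z+1,\,z,\,z-1,\,z$.
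\end{ex}

\section{Continued fractions of Laurent series}

We now fix the notation and prove two elementary lemmas.
The degree of a Laurent series in $1/z$ is the largest exponent of $z$ occurring in it, and $\deg0=-\infty$.

\subsection{Convergents}
\label{ConvSec}
Let $F$ be a field of characteristic zero, and let $\A\subset F[z]$ be a finite set of non-constant polynomials,
of degrees at most $\ell$.
Consider an infinite continued fraction
$$
\xi=[0;a_1,a_2,a_3,\ldots]\in F((1/z)),\qquad a_n\in\A,
$$
and its tails $\xi_n=[a_n;a_{n+1},\ldots]$.
The numerators $P_n$, the denominators $Q_n$ and the remainders $D_n=Q_n\xi-P_n$ are solutions of
\begin{equation}
\label{Rec}
V_{n+1}=a_{n+1}V_n+V_{n-1},
\end{equation}
with $(P_{-1},P_0)=(1,0)$ and $(Q_{-1},Q_0)=(0,1)$.
We write $d_n=\deg Q_n$, so that $n\le d_n\le\ell n$.

We use the following classical facts; see \cite{Sch}:
$$
\xi_{n+1}=-\frac{D_{n-1}}{D_n},\qquad D_nQ_{n-1}-D_{n-1}Q_n=(-1)^n,\qquad \deg D_n=-d_{n+1}.
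$$
Moreover, the convergents are the best approximations. Hence, if $\zeta$ is $\xi$ or one of its tails, then
\begin{equation}
\label{Bad}
\deg(Q\zeta-P)\ge-\deg Q-\ell\qquad\text{for all }P,Q\in F[z],\ Q\ne0.
\end{equation}

\subsection{The quadratic form at time $n$}
Our main object is
$$
\Phi_n(Y)=(D_nY+D_{n-1})(Q_nY+Q_{n-1})=A_nY^2+B_nY+C_n .
$$
It vanishes at $Y=\xi_{n+1}$, but its coefficients are series and not polynomials.
Put $\theta_n=1/\xi_{n+1}$ and $\eta_n=Q_{n-1}/Q_n$. The above identities give
\begin{equation}
\label{ABC}
(A_n,B_n,C_n)=\frac{(-1)^n}{1+\theta_n\eta_n}\,\bigl(\theta_n,\ \theta_n\eta_n-1,\ -\eta_n\bigr).
\end{equation}
In particular, $-\ell\le\deg A_n<0$, while $\deg B_n=0$ and $\deg C_n<0$.

\begin{lem}
\label{IntLem}
Let $F\subset\C$ be a number field with ring of integers $\Oc$.
After replacing $z$ by $z/M$, for a suitable positive integer $M$, the following holds.

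(i) The series $\xi,A_n,B_n,C_n$ belong to $\Oc[[1/z]]$.

(ii) There is $R_0\ge2$ such that these series, and their images under all embeddings $F\to\C$,
converge for $|z|>R_0$ and are bounded there by $2$.

(iii) For $|z|>R_0$, the ratios $|Q_n/Q_{n-1}|$ and $|\xi_n|$ lie between two fixed positive multiples of $|z|^{\deg a_n}$.
\end{lem}

\begin{proof}
Choose $M$ so that, after the substitution, $1/a\in z^{-1}\Oc[[1/z]]$ for all $a\in\A$.
The relations
$$
\theta_{n-1}=\frac{1}{a_n+\theta_n},\qquad \eta_n=\frac1{a_n+\eta_{n-1}}
$$
show that $\eta_n$, the truncations of the continued fraction $\theta_n$, and hence $\theta_n$ itself,
lie in $z^{-1}\Oc[[1/z]]$.
Since $\xi=\theta_0$, part (i) follows from \eqref{ABC}.

Choose $R_0$ so that $|a(z)|\ge3$ for $|z|\ge R_0$, for all $a\in\A$ and all their conjugates.
By induction, $\eta_n$ and the truncations of $\theta_n$ are bounded by $\frac12$ in this region.
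The Laurent coefficients of the truncations stabilize, so $\theta_n$ converges for $|z|>R_0$ with the same bound.
This proves (ii) and (iii).
\end{proof}

\subsection{Approximate quadratic equations}
For $G(Y)=\alpha Y^2+\beta Y+\gamma$ with coefficients in $F[z]$, we call
$\max(\deg\alpha,\deg\beta,\deg\gamma)$ the \emph{size} of $G$.

\begin{lem}
\label{RigidLem}
Let $\zeta$ be a tail of $\xi$, and let $G$ and $\widetilde G$ be non-zero and of size at most $j$.
If $G(\zeta)$ and $\widetilde G(\zeta)$ both have degree less than $-3j-\ell$,
then $G$ and $\widetilde G$ are proportional over $F(z)$.
\end{lem}

\begin{proof}
By \eqref{Bad}, the leading coefficients $\alpha$ and $\tilde\alpha$ are non-zero.
The series
$$
\tilde\alpha\,G(\zeta)-\alpha\,\widetilde G(\zeta)
=(\tilde\alpha\beta-\alpha\tilde\beta)\,\zeta+(\tilde\alpha\gamma-\alpha\tilde\gamma)
$$
has degree less than $-2j-\ell$.
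By \eqref{Bad} again, the first bracket vanishes.
The second is then a polynomial of negative degree, so it vanishes too.
\end{proof}

\section{The main theorems}

We state the results here and prove them in Sections~\ref{ProofSec} and~\ref{QSec}.

\subsection{The periodicity theorem}

\begin{defn}
A germ of meromorphic function has \emph{finitely many singularities}
if there is a finite set $\Sigma\subset\C$ such that the germ continues meromorphically
along every path in $\C\setminus\Sigma$ starting in its domain.
\end{defn}

The continuation may be multivalued, and poles do not count as singularities.
Algebraic functions have this property, and so do solutions of linear differential equations
with polynomial coefficients and quotients of such solutions.

\begin{thm}
\label{MainThm}
Let $\xi$ be an infinite continued fraction whose partial quotients belong to a finite set of
non-constant polynomials with algebraic coefficients.
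If the germ of $\xi$ at $\infty$ has finitely many singularities,
then the continued fraction is eventually periodic, and $\xi$ is a quadratic function.
\end{thm}

For algebraic series, there is no restriction on the coefficients.

\begin{cor}
\label{KhinCor}
Let $F$ be any field of characteristic zero, and let $\xi\in F((1/z))$ be algebraic of degree at least $3$ over $F(z)$.
Then $\xi$ has infinitely many distinct partial quotients.
\end{cor}

\begin{proof}
Suppose that the partial quotients form a finite set $\A$.
We may assume that $\xi$ has negative degree.
Let $G(z,Y)$ be a non-zero polynomial with $G(z,\xi)=0$.
Let $\Lambda\subset F$ be the $\Q$-algebra generated by the non-zero coefficients of $G$,
of the elements of $\A$ and of their differences, together with the inverses of all these coefficients.
Then $\xi\in\Lambda((1/z))$.

By the Nullstellensatz, there is a homomorphism $\Lambda\to\overline\Q$.
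It preserves the degrees of the elements of $\A$, keeps them distinct, and does not annihilate $G$.
The image of $\xi$ is therefore an algebraic function to which Theorem~\ref{MainThm} applies.
Hence the partial quotients of $\xi$ are eventually periodic, and $\xi$ is quadratic, a contradiction.
\end{proof}

\subsection{Lagrange's theorem for $q$-deformed reals}

\begin{thm}
\label{QThm}
For a real number $x$, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $x$ is rational or quadratic;
\item[(b)] $[x]_q$ is algebraic over $\C(q)$;
\item[(c)] $[x]_q$ satisfies a non-trivial linear differential equation with coefficients in $\C[q]$;
\item[(d)] the germ of $[x]_q$ at $q=0$ has finitely many singularities.
\end{enumerate}
\end{thm}

\begin{ex}
The series $[\sqrt[3]{2}]_q$, $[e]_q$ and $[\pi]_q$ are transcendental,
and their coefficients satisfy no linear recurrence with polynomial coefficients.
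No information on the continued fractions of $\sqrt[3]{2}$ or $\pi$ is needed, other than their aperiodicity.
\end{ex}

\section{Stahl's compact set}

This section contains the one deep result that we quote.

\subsection{Existence and symmetry}
Among the compact sets outside which a germ at $\infty$ is single-valued and meromorphic,
there is one of minimal capacity.
Its structure was determined by Stahl \cite{St1}.
An exposition for meromorphic continuation is given in \cite{St3}; see also \cite{St2,AY}.

\begin{prop}[Stahl]
\label{Stahl}
Let $\xi$ be a germ holomorphic at $\infty$ with finitely many singularities.
There is a compact set $K\subset\C$ with the following properties.
\begin{enumerate}
\item
The set $\Omega=(\C\cup\{\infty\})\setminus K$ is connected, and $\xi$ extends to a meromorphic function on $\Omega$.
\item
The set $K$ is the disjoint union of a finite set $E$ and of finitely many (possibly no) open analytic arcs with endpoints in $E$.
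\item
At every point of an arc, the Green function $g$ of $\Omega$ with pole at $\infty$
has equal derivatives in the two opposite normal directions.
\item
The continuations of $\xi$ from the two sides of an arc are different.
\end{enumerate}
\end{prop}

We enlarge $E$ so that it contains $\Sigma\cap K$.
If there is at least one arc, then $g$ is positive and harmonic on $\Omega\setminus\{\infty\}$,
and $g-\log|z|$ is bounded near $\infty$.
It extends to a continuous subharmonic function on $\C$ that vanishes on the arcs.

\subsection{The neighborhood of an arc}
\label{LocSec}
Every compact subarc has arbitrarily small simply connected neighborhoods $U$ that are
divided by $K$ into two sides $U^+$ and $U^-$.
By (3) and the reflection principle, for small $U$ there is a harmonic function $h$ on $U$ such that
\begin{equation}
\label{Refl}
g=h\ \text{ on }U^+,\qquad g=-h\ \text{ on }U^-.
\end{equation}
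The restrictions of $\xi$ to $U^\pm$ extend to meromorphic functions $\xi^\pm$ on $U$.
By (4), the jump $w=\xi^+-\xi^-$ is not identically zero.

Let $Z$ consist of $E$, the poles of $\xi$ in $\Omega$, and the points of the arcs
at which $\xi^+$ or $\xi^-$ has a pole or $w$ vanishes.
This set is compact, and all its accumulation points lie in $E$.
We always take $U$ so small that $\xi^\pm$ and $1/w$ are holomorphic on $U\setminus Z$.

\section{Proof of Theorem \ref{MainThm}}
\label{ProofSec}

We keep the notation of Section~\ref{ConvSec}, where $F\subset\C$ is now a number field,
and we rescale $z$ as in Lemma~\ref{IntLem}.
Fix $K$ as in Proposition~\ref{Stahl}, and $R>R_0$ such that $K$, and hence $Z$, lies in the disc $|z|<R$.
For a polynomial $p$, we write $\|p\|=\max_{|z|\le R}|p(z)|$.

In Sections~\ref{GrowSec} and~\ref{CrossSec}, we assume that $K$ contains an arc.
On a neighborhood $U$ as above, we put $D_n^\pm=Q_n\xi^\pm-P_n$, so that
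\begin{equation}
\label{Jump}
D_n^+-D_n^-=w\,Q_n.
\end{equation}

\subsection{Growth of the convergents}
\label{GrowSec}
The next statement is a form of the asymptotics of Stahl \cite{St2} and Gonchar--Rakhmanov \cite{GR}.
We include a proof, since $\xi$ may have infinitely many poles.

\begin{prop}
\label{Growth}
As $n\to\infty$, one has
\begin{align*}
|Q_n|&\le e^{\,d_ng+o(n)}&&\text{on }\C,\\
|D_n|&\le e^{-d_ng+o(n)}&&\text{on }\C\setminus(K\cup Z),\\
|D_n^\pm|&\le e^{\mp d_nh+o(n)}&&\text{on }U\setminus Z,
\end{align*}
uniformly on compact subsets.
\end{prop}

\begin{proof}
We use three standard facts; see \cite[Section 3.2]{Hor}.
A sequence of subharmonic functions on a domain, locally bounded above and not tending to $-\infty$ locally uniformly,
has a subsequence that converges in $L^1_{\rm loc}$ and almost everywhere to a subharmonic function.
If the limit is at most a continuous function $f$, then the terms are at most $f+o(1)$ on compact sets (Hartogs' lemma).
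An inequality between subharmonic functions that holds almost everywhere holds everywhere.

By \eqref{Rec}, $|P_n|$ and $|Q_n|$ grow at most exponentially on compact sets.
Every subsequence therefore has a further subsequence along which
$$
\frac{\log|Q_n|}{d_n}\to u\ \text{ on }\C,\qquad
\frac{\log|D_n|}{d_n}\to v\ \text{ on }\Omega\setminus\{\infty\},
$$
with $u$ and $v$ subharmonic and bounded above on bounded sets.
The poles of $D_n$ cause no difficulty: locally, they are removed by a factor that does not depend on $n$.
By Lemma~\ref{IntLem}(iii) and \eqref{ABC}, in the region $|z|>R_0$ the function $u-\log|z|$ is bounded and harmonic, and $v=-u$.
Thus
$$
\tilde u=u-g,\qquad \tilde v=v+g
$$
are subharmonic on $\Omega$. Near the set $|z|\ge R$, including $\infty$, they are harmonic and satisfy $\tilde u+\tilde v=0$.
We will show that both vanish identically.

Given $U$, we may also assume that $d_n^{-1}\log|D_n^\pm|\to v^\pm$ on $U$, where $v^\pm=v$ on $U^\pm$.
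By \eqref{Jump},
\begin{equation}
\label{Ultra}
\text{each of }u,\ v^+,\ v^-\text{ is at most the maximum of the other two.}
\end{equation}

\medskip
\noindent\emph{Step 1: a maximum principle across an arc.}
Let $\lambda$ be harmonic on $U$, and let $z_0\in U\cap K$.
Suppose that $\max(\tilde u,\tilde v)+\lambda$ is at most $M$ on $U\setminus K$ and has upper limit $M$ at $z_0$.
We claim that each of $\tilde u+\lambda$ and $\tilde v+\lambda$ equals $M$ on a non-empty open subset of $U\setminus K$.

By upper semicontinuity, one of $u,v^+,v^-$ is at least $M-\lambda(z_0)$ at $z_0$.
By \eqref{Ultra}, this is true of $v^+$ or $v^-$, and by symmetry we may assume it is true of $v^-$.
The function $\varphi=v^--h+\lambda$ is subharmonic on $U$, and $\varphi(z_0)\ge M$.
By \eqref{Refl} and \eqref{Ultra},
$$
\varphi=\tilde v+\lambda\ \text{ on }U^-,\qquad
\varphi\le\max(\tilde u,\ \tilde v-2g)+\lambda\ \text{ on }U^+.
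$$
Hence $\varphi\le M$ almost everywhere, and so $\varphi\equiv M$.
This gives $\tilde v+\lambda=M$ on $U^-$ and, since $g>0$, also $\tilde u+\lambda=M$ on $U^+$.

\medskip
\noindent\emph{Step 2: the maximum is attained on the circle $|z|=R$.}
For $\tau>0$, put $\lambda=\tau\sum_{e\in E}\log|z-e|$.
Let $M_\tau$ be the supremum of $\max(\tilde u,\tilde v)+\lambda$ on $\Omega\cap\{|z|\le R\}$.
A maximizing sequence cannot accumulate at $E$, where $\lambda=-\infty$.
If it accumulates on an arc, then $M_\tau$ is attained in $\Omega$ by Step~1.
Otherwise it is attained in $\Omega$ by upper semicontinuity.
The set $\Omega\cap\{|z|<R\}$ is connected, so the maximum principle shows that $M_\tau$ is attained on $|z|=R$.

Let $M$ be the maximum of $\max(\tilde u,\tilde v)$ on this circle.
Letting $\tau\to0$, we obtain $\tilde u,\tilde v\le M$ on $\Omega\cap\{|z|\le R\}$.
The same holds for $|z|\ge R$ by harmonicity.

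\medskip
\noindent\emph{Step 3.}
One of $\tilde u,\tilde v$ attains its supremum $M$ inside $\Omega$, so it is constant.
By Step~1 with $\lambda=0$, the other one attains $M$ too, and is also constant.
Since their sum vanishes near $\infty$, we get $M=0$.

Thus $u=g$ and $v=-g$.
It follows that $v^+=-h$ on $U^+$, and that $v^+\le\max(u,v)=-h$ on $U^-$ by \eqref{Ultra}.
Similarly, $v^-\le h$ on $U$.
These conclusions hold for every subsequential limit, so Hartogs' lemma completes the proof.
\end{proof}

\subsection{Crossing the arcs}
\label{CrossSec}
Let $\Theta_n$ denote any of the three functions
$$
A_n^2,\qquad A_nB_n,\qquad A_nC_n .
$$
Up to a very small error, $\Phi_n$ changes sign across an arc, so that $\Theta_n$ does not see the arc at all.
This is the ``opening of lenses'' of Deift and Zhou \cite{DZ}, used here in a $\bar\partial$-form as in \cite{MM}.
No analysis near the points of $E$ will be required.

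\begin{prop}
\label{Cross}
Let $W$ be an open set with $Z\subset W\subset\{|z|<R\}$.
There is $c>0$ such that, uniformly for all polynomials $p$,
$$
\Bigl|\oint_{|z|=R}p\,\Theta_n\,dz\Bigr|\le e^{o(n)}\Bigl(\sup_W|p|+e^{-cn}\|p\|\Bigr).
$$
\end{prop}

\begin{proof}
By Proposition~\ref{Growth}, $|\Theta_n|\le e^{o(n)}$ on compact subsets of $\C\setminus(K\cup Z)$.

On a neighborhood $U$ of a compact subarc, put
$$
\Psi^\pm(Y)=D_n^\pm Y+D_{n-1}^\pm,\qquad N(Y)=\frac{\Psi^+(Y)\,\Psi^-(Y)}{w}.
$$
By \eqref{Jump}, we have $Q_nY+Q_{n-1}=(\Psi^+-\Psi^-)/w$. Therefore
$$
\Phi_n=-N+\frac{(\Psi^+)^2}{w}\ \text{ on }U^+,\qquad
\Phi_n=N-\frac{(\Psi^-)^2}{w}\ \text{ on }U^-.
$$
Define $\Theta_n^0$ from the coefficients of $N$ in the same way as $\Theta_n$ is defined from those of $\Phi_n$.
It is holomorphic on $U\setminus Z$, and is unchanged when $N$ is replaced by $-N$.
By Proposition~\ref{Growth}, on compact subsets of $U\setminus Z$ we have
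\begin{equation}
\label{Lens}
|\Theta_n^0|\le e^{o(n)},\qquad\text{and}\qquad
|\Theta_n-\Theta_n^0|\le e^{-2ng+o(n)}\ \text{ off }K.
\end{equation}

Choose a smooth function $\psi$ that vanishes near $Z$ and equals $1$ outside a compact subset of $W$.
Let $S$ be the intersection of its support with the disc $|z|\le R$.
Then $K\cap S$ is covered by finitely many disjoint neighborhoods $U$ in the open disc, at most one for each arc.
Choose a smooth function $\chi$, compactly supported in their union and equal to $1$ near $K\cap S$.
The function
$$
\widetilde\Theta_n=\psi\cdot\bigl((1-\chi)\Theta_n+\chi\Theta_n^0\bigr)
$$
is smooth on the closed disc and equals $\Theta_n$ near its boundary. We have
$$
\bar\partial\widetilde\Theta_n=\bigl((1-\chi)\Theta_n+\chi\Theta_n^0\bigr)\,\bar\partial\psi
+\psi\,(\Theta_n^0-\Theta_n)\,\bar\partial\chi .
$$
The first term is supported in $W$ and is at most $e^{o(n)}$.
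The second is supported in a fixed compact subset of $\Omega$, on which $2g\ge c$ for some $c>0$.
By \eqref{Lens}, it is at most $e^{-cn+o(n)}$.
It remains to apply Stokes' formula to $p\,\widetilde\Theta_n\,dz$.
\end{proof}

\subsection{A small integer polynomial}

\begin{lem}
\label{SmallLem}
For every $\rho>0$, there are $m\ge1$ and a non-zero $H\in\Z[z]$ such that
$$
\deg H\le m,\qquad \|H\|\le(4R)^m,\qquad |H|<\rho^m\ \text{ on }Z.
$$
\end{lem}

\begin{proof}
Suppose first that $Z$ consists of $s$ points.
There are more than $2^{m^2}$ polynomials of degree at most $m$ with coefficients in $\{0,1,\ldots,2^m\}$.
Their values on $Z$ lie in a cube of side $2(4R)^m$ in $\mathbb{R}^{2s}$.
By the box principle, two of them differ on $Z$ by $O\bigl((4R)^m2^{-m^2/2s}\bigr)$.
For large $m$, their difference has the required properties.

In general, put $\rho_1=\rho^2/4R$, and apply the finite case to $E$ and $\rho_1$ to obtain $H_1$ and $m_1$.
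The points of $Z$ where $|H_1|\ge\rho_1^{m_1}$ form a finite set, because $Z$ accumulates only at $E$.
Apply the finite case to this set to obtain $H_2$ and $m_2$.
Then take $H=H_1^{m_2}H_2^{m_1}$ and $m=2m_1m_2$.
\end{proof}

\subsection{From small integrals to quadratic equations}
Put
$$
\nu=[F:\Q],\qquad T=16R^5,\qquad \rho=T^{-\nu}.
$$
Take $H$ and $m$ from Lemma~\ref{SmallLem}, and let $W=\{|z|<R,\ |H|<\rho^m\}$.

Let $\Theta$ be $\xi$ or one of the series $\Theta_n$.
For $k\ge1$, $j=mk$ and $0\le i<4j$, consider the coefficient of $z^{-i-1}$ in $H^k\Theta$:
$$
b_i=\frac1{2\pi\sqrt{-1}}\oint_{|z|=R}z^iH^k\Theta\,dz.
$$
By Lemma~\ref{IntLem}, it belongs to $\Oc$, and all its conjugates are bounded by $4R^{4j}(4R)^j\le T^j$.
Taking the norm, we see that
\begin{equation}
\label{Liou}
|b_i|<T^{-(\nu-1)j}\quad\Longrightarrow\quad b_i=0 .
\end{equation}
Note also that
\begin{equation}
\label{Gain}
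R^{4j}\rho^j\le 2^{-j}\,T^{-(\nu-1)j}.
\end{equation}

We can now dispose of the case in which $K$ has no arcs.
In that case $\xi$ is holomorphic outside $Z$.
Take $\Theta=\xi$, and move the contour into $W$.
This gives $|b_i|=O(R^{4j}\rho^j)$.
For large $k$, all the $b_i$ with $i<4j$ vanish by \eqref{Liou} and \eqref{Gain}.
Thus $H^k\xi$ differs from a polynomial by a series of degree less than $-4j$, which contradicts \eqref{Bad}.
So $K$ contains an arc, and Proposition~\ref{Cross} applies.

\begin{prop}
\label{Approx}
There is $\kappa\in(0,1)$ with the following property.
For every large $n$, there is a non-zero $G_n(Y)=\alpha_nY^2+\beta_nY+\gamma_n$, with coefficients in $F[z]$
and of size at most $j_n=m\lfloor\kappa n\rfloor$, such that
$$
\deg G_n(\xi_{n+1})<-4j_n+2\ell .
$$
\end{prop}

\begin{proof}
Let $c$ be the constant of Proposition~\ref{Cross} for our set $W$.
Choose $\kappa\in(0,1)$ such that $(4R/\rho)^{m\kappa}\le e^c$.
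Take $k=\lfloor\kappa n\rfloor$, $j=j_n$ and $\Theta=\Theta_n$.
Then $e^{-cn}(4R)^j\le\rho^j$, and Proposition~\ref{Cross} gives
$$
|b_i|\le e^{o(n)}R^{4j}\rho^j\qquad(0\le i<4j).
$$
Since $j$ grows linearly with $n$, \eqref{Liou} and \eqref{Gain} show that these coefficients vanish for large $n$.

Hence the series $H^kA_n^2$, $H^kA_nB_n$ and $H^kA_nC_n$ differ from their polynomial parts
$\alpha_n$, $\beta_n$ and $\gamma_n$ by series of degree less than $-4j$.
These polynomials have degree at most $j$.
Moreover $\alpha_n\ne0$, because $\deg(H^kA_n^2)\ge-2\ell$.
The required estimate follows from $H^kA_n\Phi_n(\xi_{n+1})=0$ and $\deg\xi_{n+1}\le\ell$.
\end{proof}

\subsection{The equations are exact}
Dividing $G_n$ by the greatest common divisor of its coefficients preserves the conclusions of Proposition~\ref{Approx}.
We may therefore assume that these coefficients are coprime. Put
$$
G_n^*(Y)=Y^2\,G_n\Bigl(a_{n+1}+\frac1Y\Bigr).
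$$
The substitution is invertible over $F[z]$, so $G_n^*$ also has coprime coefficients.
Its size is at most $j_n+2\ell$, and
\begin{equation}
\label{Transp}
G_n^*(\xi_{n+2})=\xi_{n+2}^{\,2}\;G_n(\xi_{n+1}).
\end{equation}

Both $G_n^*$ and $G_{n+1}$ have size at most $j_n+m+2\ell$,
and their values at $\xi_{n+2}$ have degree less than $-4j_n+4\ell$.
For large $n$, Lemma~\ref{RigidLem} shows that they are proportional.
By coprimality, the factor is a non-zero constant.

Now \eqref{Transp} shows that $\deg G_n(\xi_{n+1})$ is eventually non-decreasing.
On the other hand, it tends to $-\infty$ by Proposition~\ref{Approx}.
Therefore $G_n(\xi_{n+1})=0$ for large $n$, and $\xi$ is quadratic over $F(z)$.

\subsection{Periodicity}
It remains to adapt Lagrange's argument.
Let $G$ be a quadratic polynomial over $F[z]$ with roots $\xi$ and $\xi'$ and leading coefficient $\alpha$. Then
$$
L_n(Y)=(Q_nY+Q_{n-1})^2\;G\Bigl(\frac{P_nY+P_{n-1}}{Q_nY+Q_{n-1}}\Bigr)
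$$
vanishes at $\xi_{n+1}$.
Its leading coefficient $\alpha D_n(Q_n\xi'-P_n)$ has bounded degree.
Its constant term is the leading coefficient of $L_{n-1}$, and its discriminant is that of $G$.
Hence the sizes of all the $L_n$ are bounded by some $j$.

Since $\A$ is finite, there are $n<n'$ such that $\xi_{n+1}$ and $\xi_{n'+1}$
have the same first $4j+2\ell+1$ partial quotients. Then
$$
\deg(\xi_{n+1}-\xi_{n'+1})<-4j-2\ell,\qquad\text{so that}\qquad \deg L_n(\xi_{n'+1})<-3j-\ell .
$$
By Lemma~\ref{RigidLem}, $L_n$ and $L_{n'}$ are proportional, so $\xi_{n'+1}$ is a root of $L_n$.
The discriminant of $L_n$ is a non-zero polynomial, so the difference of its two roots has degree at least $-j$.
We conclude that $\xi_{n+1}=\xi_{n'+1}$, which proves Theorem~\ref{MainThm}.
\qed

\section{Back to the Farey graph}
\label{QSec}

\subsection{Proof of Theorem \ref{QThm}}
For rational $x$, all four conditions hold.
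They are also invariant under $x\mapsto x+1$, so we may assume that $x$ is positive and irrational.
Let $\xi=\e_1-\mu([x]_q)$ be the continued fraction of Theorem~\ref{CFThm}.
It converges near $z=\infty$ by Lemma~\ref{IntLem}.
Since $\mu$ is the identity at $t=0$, the series $[x]_q$ converges near $q=0$.

If $x$ is quadratic, then its word is eventually periodic.
Hence $\xi$ is quadratic over $\Q(z)$, and $[x]_q$ is algebraic; this implication is known from \cite{MO2,LM}.
The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are classical.

Assume (d), with a finite singular set $\Sigma_0$ in the $q$-plane.
By \eqref{Change}, $t$ is a root of $t^2+zt-1=0$.
It continues holomorphically along every path in the $z$-plane that avoids $\pm2\sqrt{-1}$,
and $-t^2\in\Sigma_0$ for only finitely many values of $z$.
As $\xi$ is a rational function of $t$ and $[x]_q$, it has finitely many singularities.

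By Theorem~\ref{MainThm}, the sequence $\e_i-\e_{i+1}$ is eventually periodic, with some period $r$.
Thus $\e_{i+r}-\e_i$ is eventually constant, and the constant is zero because the $\e_i$ are bounded.
The word of $x$ is eventually periodic, so $x$ is quadratic.
\qed

\subsection{The regular heptagon}
We finish with one of the cubic equations considered in \cite{OU}.

\begin{ex}
The roots $x_1,x_2,x_3$ of $x^3+x^2-2x-1$ are permuted by $x\mapsto-1/(1+x)$.
By the modular invariance of the deformation \cite{LM}, the three series $[x_i]_q$ are permuted by
$$
\iota(X)=-\frac{1}{q(1+qX)}.
$$
By Theorem~\ref{QThm}, each of them is transcendental.
Their sum is the value at $X=[x_1]_q$ of $X+\iota(X)+\iota^2(X)$.
This rational function of $X$ is not constant, since it has a pole at $X=\infty$.
Therefore $[x_1]_q+[x_2]_q+[x_3]_q$ is transcendental as well, although $x_1+x_2+x_3=-1$.
\end{ex}

\end{document}
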